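\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\sQ}{{\mathscr Q}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\sH}{{\mathscr H}}
\newcommand{\sB}{{\mathscr B}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[Rigid kernels and real multiplication]{Rigid kernels and the Hodge conjecture for squares of $K3$ surfaces with cubic real multiplication}
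\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a projective $K3$ surface and $E$ the field of Hodge endomorphisms of its transcendental cohomology. The Hodge conjecture for $S\times S$ is known when $E$ is $\QQ$ or a CM field. We prove it for every $S$ with $E=\QQ(\cos\frac{2\pi}{7})$ and Picard number at least $7$, and for every $S$ with $E=\QQ(\cos\frac{2\pi}{9})$ and Picard number $13$. We also prove that all Hodge similarities of multiplier $2$ between $K3$ surfaces of Picard number at least $9$ are algebraic, as are those of multiplier $3$ in Picard number at least $13$. No condition is imposed on the quadratic forms. The cycles are obtained by deforming infinitesimally rigid kernels of non-invertible functors between derived categories of $K3$ surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hodge endomorphisms of $K3$ surfaces}
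We work over $\CC$, and cohomology has rational coefficients unless stated otherwise. Let $S$ be a projective $K3$ surface of Picard number $\rho(S)$. Its {\em transcendental cohomology} $T(S)\subset H^2(S,\QQ)$ is the orthogonal complement of the divisor classes. The Hodge endomorphisms of $T(S)$ form a number field $E(S)$, which we regard as a subfield of $\CC$ through its action on $H^{2,0}(S)$. This field is totally real or CM, and taking adjoints induces complex conjugation on it \cite{Za}. A homomorphism $T(S)\to T(S')$ is {\em algebraic} if it is induced by an algebraic cycle on $S\times S'$. The Hodge conjecture for $S\times S$ says precisely that every element of $E(S)$ is algebraic.

The main general result is the following, which completes work of Mukai \cite{Mu} and Nikulin.

\begin{thm}\label{thm-buskin} \cite{Bu,Hu1}
Every Hodge isometry $T(S)\to T(S')$, for projective $K3$ surfaces $S$ and $S'$, is algebraic.
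\end{thm}

The cited papers treat isometries of $H^2$; the form above follows by Witt's extension theorem. Markman extended the result to manifolds of $K3^{[n]}$-type, using hyperholomorphic bundles \cite{Ma1}.

A CM field is spanned by its elements of absolute value $1$, so Theorem \ref{thm-buskin} settles the CM case. If $E:=E(S)$ is totally real and different from $\QQ$, then $S$ is said to have {\em real multiplication}. The only isometries in $E$ are then $\pm1$. Set $m:=\dim_E T(S)$, so that $\rho(S)=22-m[E:\QQ]$. One has $m\geq 3$, and $S$ moves in a family of dimension $m-2$ with the same real multiplication \cite{vG}. Up to isogeny, the family is determined by a quadratic form of rank $m$ over $E$.

In this case the conjecture is known for particular quadratic forms. Schlickewei \cite{Sch} treats double planes branched along six lines. Floccari \cite{Fl} treats the surfaces for which $T(S)$ embeds in $U^{\oplus3}\oplus\langle -n\rangle$, and \cite{OA1} those for which it embeds in $U^{\oplus2}\oplus\langle-1\rangle^{\oplus4}$. These results require $\dim T(S)\leq 8$, and so cannot apply to a cubic field. Varesco \cite{Va} proves that $\sqrt{2}$ and $\sqrt{3}$ are algebraic when $S$ is isogenous to a surface with a symplectic automorphism of order $2$ and $3$, respectively. Van Geemen and Sch\"utt \cite{GS} use dihedral covers to construct explicit families with real multiplication by real cyclotomic fields, including those of conductors $7$ and $9$, together with cycles inducing it. A proof of the Hodge conjecture for all products of $K3$ surfaces was announced in \cite{OA2} and then withdrawn; see \cite{LS}. We use no result from it.

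\subsection{The main results}
Our results depend only on the field and on the Picard number.

\begin{thm}\label{thm-main}
Let $S$ be a projective $K3$ surface whose invariants appear in the following table. Then the Hodge conjecture holds for $S\times S$.
\[
\begin{array}{l|l|l}
E(S) & m & \rho(S)\\ \hline
\QQ(\cos\frac{2\pi}{7}) & m\leq5 & \rho\geq 7\\[2pt]
\QQ(\cos\frac{2\pi}{9}) & m=3 & \rho=13\\[2pt]
\QQ(\sqrt2) & m\leq 6 & \rho\geq10\\[2pt]
\QQ(\sqrt3),\ \QQ(\sqrt6) & m\leq4 & \rho\geq14
\end{array}
\]
\end{thm}

The first two fields are the totally real cubic fields of smallest discriminant.

\begin{cor}\label{cor-fourfolds}
Let $X$ be a projective manifold of $K3^{[2]}$-type. Assume that the field $E$ of Hodge endomorphisms of $T(X)\subset H^2(X,\QQ)$ and the number $m=\dim_ET(X)$ appear in the table. Then the Hodge conjecture holds for $X$.
\end{cor}

Let $\varphi:T(S)\to T(S')$ be an isomorphism of Hodge structures and $\varphi^\dagger$ its adjoint. The element $\varphi^\dagger\varphi$ of $E(S)\subset\CC$ is a positive real number, the {\em multiplier} of $\varphi$. Theorem \ref{thm-main} is deduced from the following more detailed statement.

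\begin{thm}\label{thm-similarities}
Let $S$ and $S'$ be projective $K3$ surfaces, and let $\varphi:T(S)\to T(S')$ be an isomorphism of Hodge structures with multiplier $\lambda$. Then $\varphi$ is algebraic in each of the following cases.
\begin{enumerate}
\item $\lambda=4\cos^2\frac{\pi}{7}$ and $\rho(S)\geq 7$.
\item $\lambda=4\cos^2\frac{\pi}{9}$ and $\rho(S)\geq 13$.
\item $\lambda=2$ and $\rho(S)\geq 9$.
\item $\lambda=3$ and $\rho(S)\geq 13$.
\end{enumerate}
\end{thm}

The three statements are proved in Section \ref{sec-proofs}. For $\QQ(\cos\frac{2\pi}{7})$ we also obtain infinitely many four-dimensional families of Picard number $4$ (Remark \ref{rem-rank-four}). We do not prove the Hodge conjecture for $S\times S$ in general. Remark \ref{rem-limits} explains why kernels of the kind constructed here reach only finitely many multipliers.

\subsection{Minimal kernels}\label{sec-def}
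Let $\Lambda(S):=H^*(S,\QQ)$, with the Mukai pairing $((r,c,s),(r',c',s'))=cc'-rs'-r's$ of signature $(4,20)$. Give it the Hodge structure of weight two whose $(2,0)$-part is $H^{2,0}(S)$.

A {\em kernel} is a perfect complex $\sP$ on a product $S_1\times S_2$ of projective $K3$ surfaces. Write its Mukai vector as $v(\sP)=\ch(\sP)\sqrt{\td}=\sum x_k\otimes y_k$, and define morphisms of Hodge structures
\[
p:\Lambda(S_1)\to\Lambda(S_2),\quad p(x)=\sum (x,x_k)y_k,
\qquad\quad a:=p^\dagger p.
\]
The usual cohomological transform of $\sP$ is the composition of $p$ with the Hodge isometry $(r,c,s)\mapsto(-r,c,-s)$. Using it in place of $p$ only conjugates $a$.

Let $\sigma$ span $H^{2,0}(S_1)$. We say that $\sP$ is {\em of type $(\lambda,M)$} if $a$ is semisimple, $a\sigma=\lambda\sigma$ with $\lambda\neq0$, and $M$ is the multiplicity of the eigenvalue $\lambda$. We say that $\sP$ is {\em rigid} if
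\[
\Ext^{<0}(\sP,\sP)=0,\qquad \Hom(\sP,\sP)=\CC,\qquad \Ext^1(\sP,\sP)=0.
\]
Every rigid kernel of type $(\lambda,M)$ satisfies $\tr(a)\geq 48-M$ (Proposition \ref{prop-semiregular}).

\begin{defi}
A rigid kernel of type $(\lambda,M)$ is {\em minimal} if $\tr(a)=48-M$.
\end{defi}

The kernel of an equivalence is minimal of type $(1,24)$. The next theorem shows that one minimal kernel, on one product of $K3$ surfaces, has consequences for all quadratic forms of sufficiently small rank.

\begin{thm}\label{thm-criterion}
Assume that a minimal kernel of type $(\lambda,M)$ exists. Set $E:=\QQ(\lambda)$, and assume that $M\geq6$ and $(M-2)[E:\QQ]\leq19$. Let $\varphi:T(S)\to T(S')$ be an isomorphism of Hodge structures with multiplier $\lambda$, for projective $K3$ surfaces $S$ and $S'$. If $\dim_ET(S)\leq M-3$, then $\varphi$ is algebraic.
\end{thm}

\subsection{Outline of the proof}
Our starting point is \cite{MMV}. There a natural sheaf on the square of a manifold of $K3^{[n]}$-type is shown to be rigid, with the aim of deforming the derived category of a $K3$ surface in non-commutative directions. Here we use rigidity to deform a non-invertible functor in such directions. We reach them by passing to twisted Fourier--Mukai partners, so that all the families in the proof are families of ordinary varieties.

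In Section \ref{sec-semireg} we show that minimal kernels are semiregular. The method, a comparison of $\dim\Ext^2$ with the rank of the action of Hochschild cohomology on the Chern character, is the one used by Markman for Weil classes \cite{Ma2}. A related inequality on Calabi--Yau fourfolds appears in \cite{BKP}. In Section \ref{sec-deform} we deform a minimal kernel along suitable period domains. In Section \ref{sec-forms} we use the Hasse--Minkowski theorem to show that two successive deformations reach every required isogeny class. This proves Theorem \ref{thm-criterion}.

In Section \ref{sec-kernels} we construct the kernels. Those with irrational multiplier are built from the permutation matrix factorizations of Brunner and Roggenkamp \cite{BR}. They are derived analogues of the dihedral correspondences of \cite{GS}. The idea that a non-invertible symmetry of a $K3$ model persists along an eigenspace of its action on the Mukai lattice appears in the physics literature \cite{AGV}. The kernels of multipliers $2$ and $3$ come from symplectic quotients, as do the cycles in \cite{Va}.

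\section{Rigid kernels and semiregularity}\label{sec-semireg}
We recall the semiregularity theorem in Section \ref{sec-semireg-map} and verify its hypothesis for minimal kernels in Section \ref{sec-inequality}.

\subsection{The semiregularity map}\label{sec-semireg-map}
Let $\sQ$ be a perfect complex on a smooth projective variety $Y$. There are natural maps
\[
HH^*(Y)\to\Ext^*(\sQ,\sQ),\quad \xi\mapsto\xi_\sQ,
\qquad\quad
s_\sQ:\Ext^*(\sQ,\sQ)\to HH_{-*}(Y).
\]
They satisfy
\begin{equation}\label{eq-module}
s_\sQ(\xi_\sQ)=\xi\cap s_\sQ(\mathrm{id}),
\end{equation}
and $s$ commutes with integral transforms \cite{CW}. The Hochschild--Kostant--Rosenberg isomorphism sends $s_\sQ(\mathrm{id})$ to $\ch(\sQ)$. It identifies the restriction of $s_\sQ$ to $\Ext^2$ with the semiregularity map
\[
\Ext^2(\sQ,\sQ)\to\bigoplus_qH^{q+2}(Y,\Omega^q_Y)
\]
of Buchweitz and Flenner \cite{BF,Ca2,Pr}. The complex $\sQ$ is {\em semiregular} if this map is injective.

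A fully faithful integral transform has a left inverse, and so is injective on Hochschild homology. It therefore takes semiregular complexes to semiregular complexes.

The following is due to Buchweitz and Flenner for sheaves over a smooth base \cite{BF}, and to Pridham in general \cite[Section 2]{Pr}.

\begin{thm}\label{thm-pridham}
Let $\mathscr Y$ be a smooth proper deformation of $Y$ over a local Artinian $\CC$-algebra $R$, and let $\sQ$ be semiregular. Assume that the horizontal lift of $\ch_k(\sQ)$ lies in $F^kH^{2k}_{dR}(\mathscr Y/R)$, for all $k$. Then every deformation of $\sQ$ over a quotient of $R$ extends to a perfect complex on $\mathscr Y$.
\end{thm}

\subsection{A numerical criterion}\label{sec-inequality}

\begin{prop}\label{prop-semiregular}
Let $\sP$ be a rigid kernel of type $(\lambda,M)$. Then
\[
\dim\Ext^2(\sP,\sP)=\tr(a)-2\geq46-M.
\]
If equality holds, then $\sP$ is semiregular.
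\end{prop}

\begin{proof}
Set $Y:=S_1\times S_2$. By Riemann--Roch, $\chi(\sP,\sP)$ is the square of $v(\sP)$ for the tensor product of the two Mukai pairings. This square is $\tr(a)$. Rigidity and Serre duality give $\chi(\sP,\sP)=2+\dim\Ext^2(\sP,\sP)$, which proves the equality.

Twist the Hochschild--Kostant--Rosenberg isomorphisms by $\sqrt{\td}$. Then $s_\sP(\mathrm{id})$ becomes $v(\sP)$, and the cap product becomes contraction with polyvector fields \cite[Theorem 1.4]{CRV}. We have $HH^2(Y)=\mathfrak n_1\oplus\mathfrak n_2$, where
\[
\mathfrak n_i=H^2(\sO_{S_i})\oplus H^1(T_{S_i})\oplus H^0(\wedge^2T_{S_i}).
\]
Each of the three summands acts on $\Lambda(S_i)_\CC$ by operators which are skew for the Mukai pairing. Evaluation on the holomorphic $2$-form is an isomorphism from $\mathfrak n_i$ onto the $22$-dimensional space $\Lambda(S_i)^{1,1}$.

Suppose that $(\xi_1,\xi_2)$ annihilates $v(\sP)$. Since $\xi_1$ is skew, this means that $\xi_2p=p\xi_1$. Taking adjoints gives $p^\dagger\xi_2=\xi_1p^\dagger$. Hence $\xi_1$ commutes with $a$, and
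\[
\xi_1\sigma\in\ker(a-\lambda)\cap\Lambda(S_1)^{1,1}.
\]
The number $\lambda=(p\sigma,p\bar\sigma)/(\sigma,\bar\sigma)$ is real, so $\ker(a-\lambda)$ contains both $\sigma$ and $\bar\sigma$. The displayed space thus has dimension $M-2$. The vector $\xi_1\sigma$ determines $\xi_1$. It also determines $\xi_2$, because $\xi_2(p\sigma)=p(\xi_1\sigma)$ and $p\sigma\neq0$.

By (\ref{eq-module}), the composition
\[
HH^2(Y)\to\Ext^2(\sP,\sP)\to HH_{-2}(Y)
\]
therefore has rank at least $44-(M-2)=46-M$. This proves the inequality. If the middle space has dimension $46-M$, then the second arrow is injective.
\end{proof}

\section{Deformations of a minimal kernel}\label{sec-deform}
Throughout this section $\sP$ is a minimal kernel of type $(\lambda,M)$ on $S_1\times S_2$, and $E:=\QQ(\lambda)$. Section \ref{sec-linear} introduces the period domains along which $\sP$ will be deformed. Their points need not be periods of deformations of $S_1$. In Section \ref{sec-partner} we find a twisted Fourier--Mukai partner for which they are, and in Section \ref{sec-deformation} we carry out the deformation.

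\subsection{Period domains}\label{sec-linear}
The {\em positive index} of a quadratic space over $\QQ$ or $\RR$ is the largest dimension of a positive definite subspace.

The operator $a$ restricts to a self-adjoint element of $E(S_1)$ which generates $E$. Hence $E$ is totally real. The map $p$ restricts to an isomorphism $T(S_1)\to T(S_2)$. For each conjugate $\lambda'\neq\lambda$ of $\lambda$, the $\lambda'$-eigenspace of $a$ in $T(S_1)_\RR$ is negative definite, and so is its image in $T(S_2)_\RR$. The map $p$ multiplies the form on this eigenspace by $\lambda'$. Thus $\lambda$ is totally positive.

Let $H\subset\Lambda(S_1)$ be the kernel of the minimal polynomial of $\lambda$ evaluated at $a$. It contains $T(S_1)$, and it is non-degenerate because $a$ is semisimple and self-adjoint. It is an $E$-vector space of dimension $M$. There is a unique symmetric $E$-bilinear form $b$ on $H$ such that $(x,y)=\Tr_{E/\QQ}b(x,y)$. Given an $E$-subspace $W\subset H$ and a real place $\nu$ of $E$, set $W_\nu:=W\otimes_{E,\nu}\RR$. We denote by $\nu_0$ the given inclusion $E\subset\RR$.

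Let $W\subset H$ be a non-degenerate $E$-subspace which contains $T(S_1)$ and has positive index $2$ over $\QQ$. Set
\[
D(W):=\{\tau\in\PP(W_\CC)\ :\ a\tau=\lambda\tau,\ (\tau,\tau)=0,\ (\tau,\bar\tau)>0\}.
\]
This is the complex manifold of oriented positive planes in $W_{\nu_0}$, and it contains $\sigma$. The subspace $p(W)\subset\Lambda(S_2)$ contains $T(S_2)$. It is non-degenerate and has the same signature as $W$, since $\lambda$ is totally positive.

For $\tau\in D(W)$, the lines $\tau$ and $p\tau$ are the $(2,0)$-parts of Hodge structures of $K3$ type on $\Lambda(S_1)$ and $\Lambda(S_2)$. The map $p$ is a morphism for these Hodge structures. Indeed, $p^\dagger(p\tau)=\lambda\tau$, so $p$ maps $\{\tau,\bar\tau\}^\perp$ into $\{p\tau,p\bar\tau\}^\perp$.

\subsection{Passing to a twisted Fourier--Mukai partner}\label{sec-partner}
Given an \'etale locally trivial $\PP^{r-1}$-bundle $\pi:P\to Z$, set $\eta:=c_1(T_\pi)/r$, and let $\mathrm{ad}(P):=\pi_*T_\pi$ be the adjoint bundle.

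\begin{lem}\label{lem-partner}
Let $S$ be a projective $K3$ surface. Let $W\subset\Lambda(S)$ be a non-degenerate subspace which contains $T(S)$, has positive index $2$, and has dimension at most $19$. Then there exist a projective $K3$ surface $Z$ with a primitive nef and big class $\ell$, a projective bundle $\pi:P\to Z$, a fully faithful integral transform $\Theta:D^b(S)\to D^b(P)$, and a Hodge isometry $\psi:\Lambda(S)\to\Lambda(Z)$, with the following properties.
\begin{enumerate}
\item\label{item-W} $\psi(W)$ is contained in $\ell^\perp\subset H^2(Z,\QQ)$.
\item\label{item-ad} $H^2(Z,\mathrm{ad}(P))=0$.
\item\label{item-ch} The cohomological correspondence by which $\Theta$ acts on Chern characters is
\[
x/\sqrt{\td_S}\ \longmapsto\ \pi^*\bigl(\psi(x)/\sqrt{\td_Z}\bigr)\,e^{\eta},\qquad x\in\Lambda(S).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Step 1: The surface $Z$. The space $N:=W^\perp$ consists of algebraic classes and has signature $(2,k)$ with $k\geq3$. It is isotropic by Meyer's theorem, and so is spanned by its isotropic vectors. The algebraic classes of rank zero form a space of positive index $1$. Hence $N$ contains a primitive integral isotropic vector $w$ of positive rank.

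For a generic polarization, the moduli space $Z$ of stable sheaves on $S$ with Mukai vector $w$ is a projective $K3$ surface. The twisted universal sheaf gives an equivalence $\Psi:D^b(S)\to D^b(Z,\alpha)$ which takes these sheaves to points \cite{Mu,Ca1,Yo}.

Given an $\alpha$-twisted vector bundle $V$ of rank $r$, let $\kappa(V)$ be the $r$-th root of $\ch(V^{\otimes r}\otimes\det V^{-1})$ with constant term $r$. For an $\alpha$-twisted complex $G$, on $Z$ or on a product with $Z$, set
\[
\ch_V(G):=\ch(G\otimes V^\vee)/\kappa(V^\vee).
\]
Applied to the kernel of $\Psi$, the class $\ch_V\sqrt{\td}$ defines a Hodge isometry $\psi:\Lambda(S)\to\Lambda(Z)$, which takes $w$ to the class $pt$ of a point \cite{Mu,Ca1}. Changing $V$ multiplies $\psi$ by the exponential of a rational divisor class. Hence
\[
L:=(\psi(N)\cap pt^\perp)/\QQ pt\ \subset\ pt^\perp/\QQ pt=H^2(Z,\QQ)
\]
does not depend on $V$. It consists of divisor classes and has positive index $1$.

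Step 2: The class $\ell$. Choose a primitive class $\ell\in L$ in the positive cone. A product of reflections in smooth rational curves $C\subset Z$ takes $\ell$ to a nef class. The Brauer class $\alpha$ is trivial on $C$, and a twisted line bundle on $C$ is a spherical object. The associated spherical twist fixes $pt$, and acts on $pt^\perp/\QQ pt$ as the reflection in $C$. After composing $\Psi$ with such twists, we may assume that $\ell$ is nef.

Step 3: The bundle $P$. We identify the numerical Grothendieck group of $(Z,\alpha)$ with that of $S$ by means of $\Psi$. The rank on $Z$ of a class $v$ is then $-(w,v)$. Choose an integral class $v\in N$, with $(w,v)<0$, which is primitive modulo $\ZZ w$. After subtracting a multiple of $w$ we have $(v,v)>0$. For a generic polarization of $Z$ there is a stable twisted sheaf of class $v$ \cite[Theorem 3.16]{Yo}.

This sheaf is slope-stable. Indeed, by genericity a subsheaf of smaller positive rank and equal slope would have a class proportional to $v$ modulo $w$, contrary to primitivity. Let $V$ be its double dual. Then $V$ is a simple twisted vector bundle, and its class lies in $v+\ZZ w\subset N$. We use this $V$ to define $\psi$, and we let $P:=\PP(V)$ be the bundle of lines in $V$. Property (\ref{item-ad}) follows from Serre duality.

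The class $\ch_V(V)=\kappa(V)$ has positive rank and no component in $H^2$. Hence $\psi(N)$ contains $H^0(Z)\oplus H^4(Z)$, and so equals $H^0(Z)\oplus L\oplus H^4(Z)$. This proves (\ref{item-W}).

Step 4: The functor $\Theta$. Let $\sO(1)$ be the dual of the tautological twisted line subbundle of $\pi^*V$. Set $\Theta(G):=\pi^*\Psi(G)\otimes\sO(1)$. This is an untwisted complex, and $\Theta$ is fully faithful because $R\pi_*\sO_P=\sO_Z$. The Euler sequence gives $c_1(\pi^*V\otimes\sO(1))=r\eta$. Hence $\ch(\pi^*G\otimes\sO(1))=\pi^*\ch_V(G)\,e^\eta$ for every twisted complex $G$. Applying this to the kernel of $\Psi$ gives (\ref{item-ch}).
\end{proof}

\subsection{The deformation}\label{sec-deformation}

\begin{prop}\label{prop-deform}
Let $W\subset H$ be as in Section \ref{sec-linear}. Assume that either $\dim_\QQ W\leq19$ or $W=T(S_1)$. Then every $\tau$ in some neighborhood of $\sigma$ in $D(W)$ has the following property. There exist projective $K3$ surfaces $Z_{1,\tau}$ and $Z_{2,\tau}$ and isometric embeddings
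\[
j_1:W\to H^2(Z_{1,\tau},\QQ),\qquad j_2:p(W)\to H^2(Z_{2,\tau},\QQ),
\]
such that $j_1\tau$ and $j_2p\tau$ are their periods, and $j_2pj_1^{-1}$ is induced on $j_1(W)$ by an algebraic cycle.

If $W=T(S_1)$, then $Z_{i,\tau}$ can be taken to be a deformation of $S_i$, and $\sP$ deforms to a minimal kernel of type $(\lambda,M)$ on $Z_{1,\tau}\times Z_{2,\tau}$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem-partner} to $(S_1,W)$ and to $(S_2,p(W))$, obtaining data $(Z_i,\ell_i,P_i,\Theta_i,\psi_i)$, $i=1,2$. If $W=T(S_1)$, take instead $P_i=Z_i=S_i$, an ample class $\ell_i$, and the identity for $\Theta_i$ and $\psi_i$. The three properties hold in that case as well.

Set $Y:=P_1\times P_2$, with projection $\pi$ to $Z_1\times Z_2$, and let $\sQ:=(\Theta_1\boxtimes\Theta_2)(\sP)$. The functor $\Theta_1\boxtimes\Theta_2$ is fully faithful. Hence $\sQ$ has no negative self-extensions, and it is semiregular by Proposition \ref{prop-semiregular}. Property (\ref{item-ch}) gives
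\begin{equation}\label{eq-chQ}
\ch(\sQ)=\pi^*\bigl(\gamma/\sqrt{\td}\bigr)\,e^{\eta_1+\eta_2},
\qquad \gamma:=(\psi_1\otimes\psi_2)\,v(\sP).
\end{equation}
Under the Mukai pairing, the tensor $\gamma$ corresponds to the map $\psi_2p\psi_1^{-1}$.

Let $\sB_i$ be an \'etale neighborhood of $(Z_i,\ell_i)$ in the moduli stack of quasi-polarized $K3$ surfaces \cite[Section 2]{Mau}. It is smooth, and it carries a smooth proper family of algebraic spaces with projective fibers. The stack of projective bundles on the fibers is algebraic \cite{HR}. It is smooth over $\sB_i$ at $P_i$, by property (\ref{item-ad}). After refining $\sB_i$, the bundle $P_i$ therefore extends to the family. We obtain a smooth proper family $\mathscr Y\to\sB:=\sB_1\times\sB_2$ with special fiber $Y$.

By property (\ref{item-W}) and the local Torelli theorem, the pair of periods $(\psi_1\tau,\psi_2p\tau)$ defines a holomorphic map $\Delta\to\sB$, where $\Delta$ is a small ball around $\sigma$ in $D(W)$. Let $Z_{i,\tau}$ be the corresponding surfaces. Let $j_i$ be the restriction of $\psi_i$, followed by parallel transport.

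By the last paragraph of Section \ref{sec-linear}, the parallel transport $\gamma_\tau$ of $\gamma$ defines a morphism of Hodge structures $\Lambda(Z_{1,\tau})\to\Lambda(Z_{2,\tau})$. So each homogeneous component of $\gamma_\tau$ is a Hodge class. The classes $\td$ and $\eta_i$ extend over the family. By (\ref{eq-chQ}), each $\ch_k(\sQ)$ remains of type $(k,k)$ along $\Delta$. Theorem \ref{thm-pridham} now extends $\sQ$ compatibly over all infinitesimal neighborhoods of $\sigma$ in $\Delta$.

The stack of perfect complexes without negative self-extensions on the fibers of $\mathscr Y\to\sB$ is algebraic and locally of finite presentation \cite{Li}. Choose a smooth chart $\mathfrak U$ of it at $\sQ$. The formal deformation lifts to a formal map from $(\Delta,\sigma)$ to $\mathfrak U$ over $\sB$. By Artin's approximation theorem \cite{Ar} there is also a convergent map over $\sB$ through the same point. After shrinking $\Delta$, we obtain a perfect complex $\sQ_\tau$ on each fiber, whose Chern character is the parallel transport of $\ch(\sQ)$.

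It follows from (\ref{eq-chQ}) that $\pi^*\gamma_\tau$ is algebraic, and hence so is $\gamma_\tau$. Its component of codimension $2$ induces $j_2pj_1^{-1}$ on $j_1(W)$.

If $W=T(S_1)$, then $\sQ_\tau$ is a kernel on $Z_{1,\tau}\times Z_{2,\tau}$. It is rigid for $\tau$ near $\sigma$, by semicontinuity. Its operator $a$ is the parallel transport of that of $\sP$, and $a\tau=\lambda\tau$. Hence it is minimal of type $(\lambda,M)$.
\end{proof}

\section{Reaching every isogeny class}\label{sec-forms}
In this section we prove Theorem \ref{thm-criterion}.

\subsection{Quadratic forms over a totally real field}
All quadratic spaces below are non-degenerate spaces over a totally real number field $E$. We use the following standard facts \cite[\S\S 63, 66]{OM}.

One space embeds in another if and only if it does so at every place. At a finite place the embedding always exists when the codimension is at least $3$. At a finite place a ternary space fails to represent at most one square class, and at almost all finite places it represents all of them. A binary space represents at least two square classes at every finite place.

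\begin{lem}\label{lem-binary}
Let $A$ and $B$ be quadratic spaces with $\dim A\geq3$ and $\dim B\geq4$. Assume that at each real place $\nu$ they have the same positive index $i_\nu\leq2$. Then there is a binary space which embeds in both and has positive index $i_\nu$ at each $\nu$.
\end{lem}

\begin{proof}
By weak approximation, choose a non-isotropic $x\in A$ whose square is positive at every $\nu$ with $i_\nu>0$. This square is represented by $B$ at every place, and hence by a vector $x'\in B$.

The complements $A':=x^\perp$ and $B':=x'^\perp$ have dimensions at least $2$ and $3$. Both have positive index $\max(i_\nu-1,0)$ at $\nu$. At each of the finitely many finite places where $B'$ omits a square class, $A'$ represents a different one. Choose a non-isotropic $y\in A'$ whose square avoids the omitted classes and is positive at every $\nu$ with $i_\nu=2$. This square is represented by $B'$. The span of $x$ and $y$ is the required space.
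\end{proof}

\subsection{Proof of Theorem \ref{thm-criterion}}
Let $\sP$ be a minimal kernel of type $(\lambda,M)$ on $S_1\times S_2$. We keep the notation of Section \ref{sec-linear}.

Step 1: We may assume that $\dim_ET(S_1)=2$. The planes in $T(S_1)_{\nu_0}$ which are defined over $E$ are dense in the Grassmannian. So there are points $\tau\in D(T(S_1))$, arbitrarily close to $\sigma$, which lie in the complexification of a two-dimensional $E$-subspace. The second part of Proposition \ref{prop-deform} gives a minimal kernel of the same type at such a point. The transcendental cohomology of $Z_{1,\tau}$ is contained in that subspace. It is an $E$-subspace whose component at $\nu_0$ contains a plane, and so the two are equal. Replace $\sP$ by the new kernel.

Let $B$ be the orthogonal complement of $T(S_1)$ in $H$. Then $\dim_EB=M-2\geq4$. Let $i_\nu$ be the positive index of $B_\nu$. Since $\Lambda(S_1)$ has positive index $4$, we have $\sum_\nu i_\nu\leq2$.

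Step 2: We embed $T:=T(S)$ in $H$. The operator $\varphi^\dagger\varphi$ makes $T$ an $E$-vector space, of dimension $m\leq M-3$. Its intersection form is the trace of an $E$-valued form. The signatures of $T$ and $H$ are as follows.
\[
\begin{array}{c|c|c}
 & T_\nu & H_\nu\\ \hline
\nu=\nu_0 & (2,\ m-2) & (2+i_\nu,\ M-2-i_\nu)\\
\nu\neq\nu_0 & (0,\ m) & (i_\nu,\ M-i_\nu)
\end{array}
\]
Thus $T$ embeds in $H$ at every real place. It does so at every finite place, as $M-m\geq3$. We may therefore regard $T$ as an $E$-subspace of $H$. The operator $a$ then restricts to $\varphi^\dagger\varphi$ on $T$.

The complement $A$ of $T$ in $H$ has dimension at least $3$ and positive indices $i_\nu$. By Lemma \ref{lem-binary}, $A$ and $B$ contain isometric binary subspaces with these positive indices. By Witt's theorem we can change the embedding of $T$ so that the two binary subspaces coincide. Let $W\subset H$ be the orthogonal complement of this common subspace. Then $W$ contains both $T$ and $T(S_1)$, has positive index $2$, and satisfies $\dim_\QQ W=(M-2)[E:\QQ]\leq19$.

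Step 3: We move the period of $S$ close to $\sigma$. This period is a point of $D(W)$, and $O(W_{\nu_0})$ acts transitively on $D(W)$. The $E$-linear isometries of $W$ are dense in $O(W_{\nu_0})$, since that group is generated by reflections and $W$ is dense in $W_{\nu_0}$. Compose the embedding $T\subset W$ with a suitable such isometry. We may then assume that the period $\tau$ of $S$ lies in the neighborhood given by Proposition \ref{prop-deform}.

Step 4: The transcendental cohomology of a $K3$ surface is the smallest rational subspace whose complexification contains the period. Hence $T(Z_{1,\tau})=j_1(T)$ and $T(Z_{2,\tau})=j_2p(T)$. For $x,y\in T$ we have
\[
(px,py)=(ax,y)=(\varphi x,\varphi y).
\]
So $\iota:=\varphi\circ(j_2p)^{-1}:T(Z_{2,\tau})\to T(S')$ is a Hodge isometry. We have factored $\varphi$ as
\[
T(S)\xrightarrow{\ j_1\ }T(Z_{1,\tau})\xrightarrow{\ j_2pj_1^{-1}\ }T(Z_{2,\tau})\xrightarrow{\ \iota\ }T(S').
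\]
The outer maps are algebraic by Theorem \ref{thm-buskin}, and the middle map by Proposition \ref{prop-deform}. \qed

\section{Construction of minimal kernels}\label{sec-kernels}
We construct minimal kernels with rational multiplier in Section \ref{sec-quotients}, and with cubic multiplier in Section \ref{sec-factorizations}. The results of the introduction are deduced in Section \ref{sec-proofs}.

\subsection{Symplectic quotients}\label{sec-quotients}

\begin{prop}\label{prop-quotients}
Minimal kernels of types $(2,16)$ and $(3,12)$ exist.
\end{prop}

\begin{proof}
Let $n\in\{2,3\}$, and let $G=\ZZ/n$ act faithfully and symplectically on a projective $K3$ surface $S_1$. Each $g\neq1$ has $24/(n+1)$ isolated fixed points \cite[Chapter 15]{Hu2}, and this number is its trace on $\Lambda(S_1)$. The invariant subspace of $\Lambda(S_1)$ therefore has dimension $M=48/(n+1)$.

Let $S_2$ be the minimal resolution of $S_1/G$. The McKay correspondence \cite{BKR} identifies $D^b(S_2)$ with the equivariant derived category of $S_1$. Let $\sP$ be the kernel of the induction functor. Writing $\Gamma_g$ for the graph of $g$, adjunction gives
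\[
\Ext^*(\sP,\sP)=\bigoplus_{g\in G}\Ext^*_{S_1\times S_1}(\sO_{\Gamma_1},\sO_{\Gamma_g}).
\]
The summand for $g=1$ is $HH^*(S_1)$. The others lie in degree $2$, because the graphs meet transversally. So $\sP$ is rigid.

Restriction is adjoint to induction, and so $a$ is conjugate to $\sum_g g$. Hence $\sP$ is of type $(n,M)$, and $\tr(a)=nM=48-M$.
\end{proof}

\subsection{Permutation factorizations}\label{sec-factorizations}
Let $d\in\{7,9\}$ and $\zeta:=e^{2\pi i/d}$. Consider $F:=x^d+h(y_1,y_2,y_3)$, where $\deg x=1$, $\deg y_i=q_i$, and
\[
\begin{array}{c|c|c}
d & (q_1,q_2,q_3) & h\\ \hline
7 & (1,2,3) & y_1^7+y_1y_3^2+y_3y_2^2\\
9 & (1,3,4) & y_1^9+y_1y_3^2+y_2^3
\end{array}
\]
The polynomial $F$ is homogeneous of degree $d=1+q_1+q_2+q_3$ and has an isolated singularity. It defines a $K3$ orbifold in the weighted projective stack. The singular points of the coarse space are of types $A_1$ and $A_2$ for $d=7$, and of type $A_3$ for $d=9$. Let $S_0$ be the minimal resolution.

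By Orlov's theorem \cite{Or} and the McKay correspondence \cite{BKR,CT}, the category $D^b(S_0)$ is equivalent, as a dg category, to the category of graded matrix factorizations of $F$. In the latter, the degree shift $(d)$ is the functor $[2]$.

Let $G:=\{(s,t)\in(\CC^*)^2:s^d=t^d\}$. By \cite{To} and \cite[Section 5]{BFK}, the $G$-equivariant factorizations of $F(x,y)-F(x',y')$ form a full subcategory of $D^b(S_0\times S_0)$, compatibly with the integral transforms they define. A graded factorization $K$ is equivariant for the diagonal $\CC^*\subset G$, and so has an induced $G$-equivariant factorization $\Ind K$. Let $\gamma_k:=(1,\zeta^k)\in G$. Adjunction gives
\begin{equation}\label{eq-sectors}
\Ext^t(\Ind K,\Ind K)=\bigoplus_{k\in\ZZ/d}\Hom(K,\gamma_k^*K[t]).
\end{equation}

Let $\Delta_h$ be the Koszul factorization of $h(y)-h(y')$ associated to the diagonal $y=y'$. For $I\subset\ZZ/d$ set $f_I:=\prod_{i\in I}(x-\zeta^ix')$. Let $P_I$ be the factorization $x^d-x'^d=f_I\cdot f_{I^c}$, graded so as to correspond to the module $\CC[x,x']/(f_I)$. Then $\Ind(P_{\{0\}}\otimes\Delta_h)$ is the kernel of the identity functor \cite{BFK}. Define
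\[
\sP_d:=\Ind(P_{\{0,1\}}\otimes\Delta_h)\in D^b(S_0\times S_0).
\]

\begin{lem}\label{lem-ext}
The kernel $\sP_d$ is rigid. The dimension of $\Ext^2(\sP_d,\sP_d)$ is $38$ for $d=7$ and $40$ for $d=9$.
\end{lem}

\begin{proof}
Given graded factorizations $K$ and $K'$, let $\sH(K,K')$ be the sum of the spaces $\Hom(K,K'(j)[\epsilon])$, over $j\in\ZZ$ and $\epsilon\in\{0,1\}$. Give such a summand the {\em weight} $2j+d\epsilon$. Since $d$ is odd, $\Hom(K,K'[t])$ is exactly the part of weight $td$. We record dimensions by a Poincar\'e polynomial in $z$, graded by weight.

Set $I:=\{0,1\}$ and $J:=\{k,k+1\}$. By the K\"unneth formula, the $k$-th summand of (\ref{eq-sectors}) is the part of weight $td$ of
\[
\sH(P_I,P_J)\otimes\sH(\Delta_h,\gamma_k^*\Delta_h).
\]

The first factor is the cohomology of the two-periodic complex with terms $\CC[x,x']/(f_J)$ and differentials $f_I$ and $f_{I^c}$. The generator of the even term has weight $0$, and that of the odd term has weight $d-4$. The even and odd cohomologies are, respectively,
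\[
f_{J\setminus I}\cdot\CC[x,x']/(f_{I\cap J},f_{I^c\cap J^c})
\qquad\text{and}\qquad
f_{I\cap J}\cdot\CC[x,x']/(f_{I\setminus J},f_{J\setminus I}).
\]
So the Poincar\'e polynomial of the first factor is
\begin{equation}\label{eq-first-factor}
\begin{cases}
(1+z^2)(1+z^2+\dots+z^{2(d-3)}) & \text{if } k=0,\\
z^{d-2}+(z^2+z^4+\dots+z^{2(d-3)}) & \text{if } k=\pm1,\\
z^{d-4}+2z^{d-2}+z^{d} & \text{otherwise.}
\end{cases}
\end{equation}

The second factor is the Jacobian ring of the restriction of $h$ to the subspace fixed by $\gamma_k$ \cite[Section 5]{BFK}. Its generator is the product of the odd Koszul generators dual to $y_i-y_i'$, over the variables which $\gamma_k$ moves. The generator thus has weight $\sum(d-2q_i)$, summed over those variables.

Suppose that $k\neq0$ and that $\gamma_k$ moves all the $y_i$. The second factor is then a line of weight $3d-2(d-1)=d+2$. So all weights in the product exceed $d$. The dimension in weight $2d$ is the coefficient of $z^{d-2}$ in (\ref{eq-first-factor}). For both values of $d$ there are six such $k$, and together they contribute $2\cdot1+4\cdot2=10$ to $\Ext^2$.

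The only other case with $k\neq0$ is $d=9$ and $k=\pm3$, where $y_2$ is fixed. The second factor has Poincar\'e polynomial $z^8(1+z^6)$. The weights in the product are odd and lie between $13$ and $23$. None is divisible by $9$, so these $k$ contribute nothing.

For $k=0$ all weights are even and non-negative, and weight $0$ occurs once. This completes the proof of rigidity.

It remains to count weight $2d$ for $k=0$. The Hilbert series of the Jacobian ring of $h$ is $\sum c_js^j=\prod_i(1-s^{d-q_i})/(1-s^{q_i})$. Its coefficients are
\[
\begin{array}{c|cccccccccccc}
j & 0&1&2&3&4&5&6&7&8&9&10&11\\ \hline
d=7 & 1&1&2&3&3&3&3&2&1&1&0&0\\
d=9 & 1&1&1&2&3&2&2&3&2&1&1&1
\end{array}
\]
By (\ref{eq-first-factor}), the dimension in weight $2d$ is $c_2+2(c_3+\dots+c_{d-1})+c_d$. This is $28$ for $d=7$ and $30$ for $d=9$. Adding $10$ gives the result.
\end{proof}

\begin{prop}\label{prop-cubic}
The kernel $\sP_7$ is minimal of type $(4\cos^2\frac\pi7,8)$, and $\sP_9$ is minimal of type $(4\cos^2\frac\pi9,6)$.
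\end{prop}

\begin{proof}
Consider the exact sequence
\[
0\to\CC[x,x']/(f_{\{1\}})(-1)\to\CC[x,x']/(f_{\{0,1\}})\to\CC[x,x']/(f_{\{0\}})\to0.
\]
It exhibits $\sP_d$ as an extension of the kernel of the identity by the kernel of an autoequivalence $\Phi$. The functor $\Phi$ is the composition of a degree shift by $\pm1$ with an automorphism $x\mapsto\zeta^{\pm1}x$. Let $u$ be the Hodge isometry of $\Lambda(S_0)$ induced by $\Phi$. Since $\Phi^d=[\pm2]$, we have $u^d=1$. The cohomological transform of $\sP_d$ is $1+u$. Hence $a$ is conjugate to the semisimple operator
\[
(1+u)^\dagger(1+u)=2+u+u^{-1}.
\]

The Hochschild homology of the category of graded factorizations is a sum of sectors indexed by the $d$-th roots of unity, and the degree shift acts trivially on the sector of the identity. The line $H^{2,0}(S_0)$ is spanned by the class of $dx\wedge dy_1\wedge dy_2\wedge dy_3$ in that sector \cite[Section 6]{BFK}. Hence $u\sigma=\zeta^{\pm1}\sigma$, and
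\[
\lambda=2+\zeta+\zeta^{-1}=4\cos^2\tfrac{\pi}{d}.
\]

Let $m_n$ be the multiplicity, as an eigenvalue of $u$, of a primitive $n$-th root of unity. Then $M=2m_d$. Proposition \ref{prop-semiregular} gives
\[
48+2\tr(u)=\tr(a)=2+\dim\Ext^2(\sP_d,\sP_d).
\]

For $d=7$, Lemma \ref{lem-ext} yields $\tr(a)=40$ and $\tr(u)=-4$. Thus $m_1-m_7=-4$ and $m_1+6m_7=24$. It follows that $m_7=4$ and $M=8$.

For $d=9$, it yields $\tr(a)=42$ and $\tr(u)=-3$. Thus $m_1-m_3=-3$ and $m_1+2m_3+6m_9=24$. It follows that $m_9\leq3$, so $M\leq6$. The inequality of Proposition \ref{prop-semiregular} gives $M\geq6$.

In both cases $\tr(a)=48-M$.
\end{proof}

\subsection{Proofs of the main results}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-similarities}]
Propositions \ref{prop-quotients} and \ref{prop-cubic} provide minimal kernels with the following invariants.
\[
\begin{array}{c|c|c|c|c}
\lambda & [E:\QQ] & M & (M-2)[E:\QQ] & (M-3)[E:\QQ]\\ \hline
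4\cos^2\frac\pi7 & 3 & 8 & 18 & 15\\[2pt]
4\cos^2\frac\pi9 & 3 & 6 & 12 & 9\\[2pt]
2 & 1 & 16 & 14 & 13\\
3 & 1 & 12 & 10 & 9
\end{array}
\]
Theorem \ref{thm-criterion} applies whenever $22-\rho(S)$ is at most the entry in the last column.
\end{proof}

We will use the following standard fact. Let $T$ be an irreducible polarized rational Hodge structure of $K3$ type, of dimension at most $19$. It embeds in the rational $K3$ lattice, by the facts recalled in Section \ref{sec-forms}. By the surjectivity of the period map, it is Hodge isometric to $T(S)$ for some projective $K3$ surface $S$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
The algebraic elements of $E(S)$ form a $\QQ$-subalgebra, so it suffices to treat one generator $e$. Since $e$ is self-adjoint, its multiplier is $e^2$. The first four fields of the table are generated by $2\cos\frac\pi7$, $2\cos\frac\pi9$, $\sqrt2$, and $\sqrt3$. Theorem \ref{thm-similarities} applies to each of these.

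Let $e=\sqrt6$. Choose $S'$ such that $T(S')$ is the Hodge structure $T(S)$ with its form multiplied by $2$. Then $e$ is the composition of the identity map $T(S)\to T(S')$, of multiplier $2$, and a map $T(S')\to T(S)$ of multiplier $3$. Both are algebraic, by Theorem \ref{thm-similarities}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fourfolds}]
Choose a projective $K3$ surface $S$ and a Hodge isometry $T(S)\to T(X)$, where $X$ carries the Beauville--Bogomolov--Fujiki form. By Witt's theorem it extends to a Hodge isometry $H^2(S^{[2]},\QQ)\to H^2(X,\QQ)$. Every such isometry is algebraic \cite{Ma1}. The inclusion $T(S)\subset H^2(S^{[2]},\QQ)$ is induced by the universal subscheme. Theorem \ref{thm-main} therefore shows that the Hodge classes in $T(X)\otimes T(X)$ are algebraic on $X\times X$. The remaining Hodge classes in $H^2(X)\otimes H^2(X)$ are sums of products of divisors.

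Restriction to the diagonal is a surjection of polarizable Hodge structures $H^2(X)\otimes H^2(X)\to H^4(X)$. So every Hodge class in $H^4(X)$ is algebraic. The other degrees are covered by the Lefschetz theorems.
\end{proof}

\begin{rem}\label{rem-rank-four}
For the kernel $\sP_7$, the space $B$ in Step 1 of the proof of Theorem \ref{thm-criterion} has dimension $6$. It therefore contains every binary space with positive indices $i_\nu$. These binary spaces have infinitely many discriminants. Their complements $W\subset H$ give infinitely many isometry classes of forms of rank $6$ over $\QQ(\cos\frac{2\pi}{7})$. Steps 3 and 4 apply to every $K3$ surface with $T(S)\cong W$. We obtain infinitely many pairwise non-isogenous four-dimensional families, of general Picard number $4$, along which the real multiplication is algebraic.
\end{rem}

\begin{rem}\label{rem-limits}
For all the kernels above, the eigenvalues of $a$ are real and non-negative. A minimal kernel with this property satisfies $M(1+\Tr_{E/\QQ}\lambda)\leq48$. If $M\geq6$, then $\lambda$ is a totally positive algebraic integer of trace at most $7$, and there are only finitely many of these. Other multipliers would require kernels for which $a$ has negative or non-real eigenvalues, or a deformation argument that does not need minimality.
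\end{rem}

\begin{thebibliography}{MMV}

\bibitem[AGV]{AGV} R. Angius, S. Giaccari, R. Volpato, {\em Topological defects in K3 sigma models}, J. High Energy Phys. (2024).

\bibitem[Ar]{Ar} M. Artin, {\em On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem[BKP]{BKP} Y. Bae, M. Kool, H. Park, {\em Counting surfaces on Calabi--Yau 4-folds I: foundations}, arXiv:2208.09474.

\bibitem[BFK]{BFK} M. Ballard, D. Favero, L. Katzarkov, {\em A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES 120 (2014).

\bibitem[BKR]{BKR} T. Bridgeland, A. King, M. Reid, {\em The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).

\bibitem[BR]{BR} I. Brunner, D. Roggenkamp, {\em B-type defects in Landau--Ginzburg models}, J. High Energy Phys. (2007).

\bibitem[BF]{BF} R.-O. Buchweitz, H. Flenner, {\em A semiregularity map for modules and applications to deformations}, Compositio Math. 137 (2003).

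\bibitem[Bu]{Bu} N. Buskin, {\em Every rational Hodge isometry between two K3 surfaces is algebraic}, J. Reine Angew. Math. 755 (2019).

\bibitem[CRV]{CRV} D. Calaque, C. Rossi, M. Van den Bergh, {\em C\u{a}ld\u{a}raru's conjecture and Tsygan's formality}, Ann. of Math. 176 (2012).

\bibitem[Ca1]{Ca1} A. C\u{a}ld\u{a}raru, {\em Nonfine moduli spaces of sheaves on K3 surfaces}, Int. Math. Res. Not. (2002).

\bibitem[Ca2]{Ca2} A. C\u{a}ld\u{a}raru, {\em The Mukai pairing, II: the Hochschild--Kostant--Rosenberg isomorphism}, Adv. Math. 194 (2005).

\bibitem[CW]{CW} A. C\u{a}ld\u{a}raru, S. Willerton, {\em The Mukai pairing, I: a categorical approach}, New York J. Math. 16 (2010).

\bibitem[CT]{CT} J.-C. Chen, H.-H. Tseng, {\em A note on derived McKay correspondence}, Math. Res. Lett. 15 (2008).

\bibitem[Fl]{Fl} S. Floccari, {\em K3 surfaces associated with varieties of generalized Kummer type} (2026).

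\bibitem[vG]{vG} B. van Geemen, {\em Real multiplication on K3 surfaces and Kuga--Satake varieties}, Michigan Math. J. 56 (2008).

\bibitem[GS]{GS} B. van Geemen, M. Sch\"utt, {\em On families of K3 surfaces with real multiplication}, Forum Math. Sigma 13 (2025).

\bibitem[HR]{HR} J. Hall, D. Rydh, {\em Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).

\bibitem[Hu1]{Hu1} D. Huybrechts, {\em Motives of isogenous K3 surfaces}, Comment. Math. Helv. 94 (2019).

\bibitem[Hu2]{Hu2} D. Huybrechts, {\em Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[LS]{LS} Y. Lekili, N. Sheridan, {\em Rigidity, flexibility, and a sign error}, arXiv:2610.30976.

\bibitem[Li]{Li} M. Lieblich, {\em Moduli of complexes on a proper morphism}, J. Algebraic Geom. 15 (2006).

\bibitem[Ma1]{Ma1} E. Markman, {\em Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic}, Compos. Math. 160 (2024).

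\bibitem[Ma2]{Ma2} E. Markman, {\em Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds}, arXiv:2502.03415.

\bibitem[MMV]{MMV} E. Markman, S. Mehrotra, M. Verbitsky, {\em Rigid hyperholomorphic sheaves remain rigid along twistor deformations of the underlying hyperk\"ahler manifold}, Eur. J. Math. 5 (2019).

\bibitem[Mau]{Mau} D. Maulik, {\em Supersingular K3 surfaces for large primes}, Duke Math. J. 163 (2014).

\bibitem[Mu]{Mu} S. Mukai, {\em On the moduli space of bundles on K3 surfaces, I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Tata Inst. Fund. Res., 1987.

\bibitem[OM]{OM} O. T. O'Meara, {\em Introduction to quadratic forms}, Springer, 1963.

\bibitem[OA1]{OA1} OpenAI, {\em Algebraic Kuga--Satake correspondences and Hodge conjectures on a K3 quadratic locus}, preprint, September 2026.

\bibitem[OA2]{OA2} OpenAI, {\em The rational Hodge conjecture for products of K3 surfaces}, preprint, October 2026, withdrawn.

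\bibitem[Or]{Or} D. Orlov, {\em Derived categories of coherent sheaves and triangulated categories of singularities}, in: Algebra, arithmetic, and geometry, Vol. II, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem[Pr]{Pr} J. P. Pridham, {\em Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).

\bibitem[Sch]{Sch} U. Schlickewei, {\em The Hodge conjecture for self-products of certain K3 surfaces}, J. Algebra 324 (2010).

\bibitem[To]{To} B. To\"en, {\em The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. 167 (2007).

\bibitem[Va]{Va} M. Varesco, {\em Hodge similarities, algebraic classes, and Kuga--Satake varieties}, Math. Z. 305 (2023).

\bibitem[Yo]{Yo} K. Yoshioka, {\em Moduli spaces of twisted sheaves on a projective variety}, in: Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45, 2006.

\bibitem[Za]{Za} Yu. Zarhin, {\em Hodge groups of K3 surfaces}, J. Reine Angew. Math. 341 (1983).

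\end{thebibliography}
\end{document}
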